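\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}

\begin{document}
\title[Invariant measures of McKean--Vlasov diffusions]{Unlikely intersections and the invariant measures of McKean--Vlasov diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A McKean--Vlasov diffusion can have several invariant measures, which represent the phases of the underlying particle system. We prove that for polynomial potentials there are only finitely many, at every temperature. On a torus of any dimension this holds, up to translation, for all trigonometric polynomials. On $\R^d$ it holds for confining polynomials with nonsingular leading form, a condition which is automatic on the line and cannot be omitted in the plane. The proof rests on an unlikely intersection theorem for partition functions, obtained by combining Ax's method with the Hodge theory of exponential integrals.
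\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be $\R^d$ or the torus $\T^d=(\R/2\pi\Z)^d$. Given a potential $V$, an even interaction potential $W$ and an inverse temperature $\beta>0$, the McKean--Vlasov diffusion on $M$ is
\begin{equation}\label{sde}
dX_t=-\nabla(V+W*\mu_t)(X_t)\,dt+\sqrt{2/\beta}\,dB_t,\qquad \mu_t=\operatorname{Law}(X_t).
\end{equation}
It describes one particle in a large system with mean-field interaction. For the potentials considered here, a gradient diffusion has the Gibbs measure as its only invariant law. So the invariant measures of \eqref{sde} are the probability measures satisfying
\begin{equation}\label{selfcons}
\mu=\frac{e^{-\beta(V+W*\mu)}\,dx}{\int_M e^{-\beta(V+W*\mu)}\,dx}.
\end{equation}
On $\R^d$ we always require $\mu$ to have enough moments for $W*\mu$ to be defined.

It has been known since the work of Dawson \cite{Daw} that \eqref{selfcons} can have several solutions. This paper answers the question of whether it can have infinitely many when $V$ and $W$ are polynomials. In that case \eqref{selfcons} is a system of transcendental equations in finitely many moments of $\mu$. If the system reduces to one equation in one unknown, finiteness comes from the fact that an analytic function has isolated zeros. With several unknowns, one has to exclude a curve of common zeros.

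\subsection{Main results}

We call a homogeneous polynomial \emph{nonsingular} if its only complex critical point is the origin.

\begin{theorem}\label{main}
Let $d\geq 1$ and $\beta>0$, and let $W$ be even.
\begin{enumerate}
\item Let $V$ and $W$ be real trigonometric polynomials on $\T^d$. Then \eqref{sde} has finitely many invariant measures, up to the translations which preserve $V$.
\item Let $V$ and $W$ be real polynomials on $\R^d$. Suppose that $V$ is nonconstant with positive definite leading form, and that either $\deg W<\deg V$ or $W$ has positive definite leading form. If the leading form of $V+W$ is nonsingular, then \eqref{sde} has finitely many invariant measures.
\end{enumerate}
\end{theorem}

The nonsingularity condition is automatic for $d=1$. In any dimension it holds, for example, if $V$ has leading form $\sum x_i^N$ and $\deg W<N$.

\begin{remark}
On the line with quadratic $W$, equation \eqref{selfcons} is a single equation for the mean. Its solutions were counted by Dawson \cite{Daw}, Tugaut \cite{Tug} and Alecio \cite{Ale} for various classes of $V$. Herrmann and Tugaut \cite{HT} constructed several invariant measures at low temperature for polynomial interactions of higher degree.

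On the circle, the Kuramoto model $V=0$, $W=-\cos x$ also reduces to one equation (see \cite{BGP1}). Bertoli, Goddard and Pavliotis \cite{BGP2} study the stationary states for potentials with several Fourier modes. Bifurcating branches of solutions are analysed in \cite{CGPS} and \cite{HL}. We know of no earlier result giving finiteness, or even discreteness, for general polynomial interactions at every temperature, including when $d=1$.
\end{remark}

\begin{remark}
Some condition on the leading form is needed when $d\geq2$. Take $V=|x|^4-|x|^2$ and $W=|x|^2$ on $\R^2$. Then \eqref{selfcons} says that $m$ is the mean of the law proportional to $e^{-\beta(|x|^4-2m\cdot x)}$. As a function of $|m|$, the length of this mean is sublinear at infinity, and its slope at $0$ is a positive multiple of $\beta^{1/2}$. Hence for large $\beta$ there is a circle of solutions. We do not prove anything about singular leading forms, such as finiteness up to isometry.
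\end{remark}

Theorem \ref{main} follows from a statement about interactions between any number of particles. Let $f_1,\dots,f_k$ be real (trigonometric) polynomials on $M$, and let $\mathcal E\in\R[m_1,\dots,m_k]$. We regard $\mathcal E$ as the energy of a measure with moments $m_i=\int f_i\,d\mu$. Put
\[
P_m=\sum_{i=1}^k\frac{\partial\mathcal E}{\partial m_i}(m)f_i,\qquad Z(m)=\int_Me^{-P_m}dx,\qquad \mu_m=\frac{e^{-P_m}dx}{Z(m)}.
\]
If $M=\R^d$, assume that the leading form of $P_m$ is independent of $m$, of degree at least $2$, positive definite and nonsingular. The set of stationary states is
\[
\mathcal S=\Big\{m\in\R^k:\ m_i=\int f_i\,d\mu_m\text{ for all }i\Big\}.
\]

\begin{theorem}\label{components}
If $m$ and $m'$ lie in the same connected component of $\mathcal S$, then $\mu_{m'}$ is a translate of $\mu_m$.
\end{theorem}

\subsection{Unlikely intersections and partition functions}

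Let $Q=\mathcal E-\sum m_i\,\partial\mathcal E/\partial m_i$. At every point of $\mathcal S$ we have
\begin{equation}\label{critical}
d\log Z=-\sum_i m_i\,d\Big(\frac{\partial\mathcal E}{\partial m_i}\Big)=dQ.
\end{equation}
The graphs of $d\log Z$ and $dQ$ are $k$-dimensional subspaces of a $2k$-dimensional space, so a curve in $\mathcal S$ is an unlikely intersection between them. We study it on its Zariski closure $B$.

On $B$ we can write $Z=\langle u,\omega\rangle$. Here $\omega$ is the class of the volume form in a twisted de Rham cohomology bundle, and $u$ is integration over $M$. Let $\g$ be the Lie algebra of the differential Galois group. Ax's method \cite{Ax1,Ax2}, in the form developed by Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, shows that $\langle u,\xi\omega\rangle=0$ along the curve for all $\xi\in[\g,\g]$. This is not yet a contradiction, and we cannot compute $\g$, because nothing is known about $B$.

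The additional input is that $\omega$ behaves like a highest weight vector. To see this we let the temperature vary. A Laplace transform in the inverse temperature carries $\omega$ to a generator of a rank one Hodge bundle, and it follows that $\omega$ and $\omega\otimes\omega$ generate irreducible connections. We also show that the Galois group over $B$ does not depend on the temperature, so that no temperature is exceptional. These facts and the positivity of $Z$ force $[\g,\g]=0$. We then deduce that the line spanned by $\omega$ is horizontal, and finish with a local Torelli argument.

Two classical ideas are used along the way. One is the description of highest weight vectors by the Casimir operator, due to Kostant and Lichtenstein \cite{Lic}. The other is the invariance of Stokes data under positive rescaling of the exponents, familiar from irregular Hodge theory \cite{Sab2}. We prove the forms of both that we need.

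\subsection{Notation and plan of the paper}

Section \ref{sec:ax} contains the consequence of Ax's method. In Section \ref{sec:irr} we prove the irreducibility statement, and in Section \ref{sec:temp} we compare different temperatures. Section \ref{sec:unlikely} proves the unlikely intersection theorem. Theorems \ref{main} and \ref{components} are deduced in Section \ref{sec:proof}.

Throughout, $B$ is a smooth irreducible complex variety and $K=\C(B)$. A \emph{connection} is an algebraic vector bundle with an integrable connection. Morphisms of connections have constant rank, and a subconnection over a dense open set extends to the whole variety. We view the differential Galois group as a subgroup of the general linear group of a fibre. By Chevalley's theorem, it is the common stabiliser of the rank one subconnections of all tensor constructions. See \cite{PS} for this theory.

To \emph{shrink} $B$ will mean to replace it by a connected finite \'etale cover of a dense open subset. A holomorphic disc in $B$ is \emph{dense} if its image is Zariski dense. After shrinking $B$, a subdisc of a dense disc lifts to a dense disc.

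\section{Critical points of solutions of linear systems}\label{sec:ax}

\begin{proposition}\label{ax}
Let $\omega$ be a section of a connection on $B$, and let $\g$ be the Lie algebra of its Galois group. Let $u$ be a horizontal section of the dual connection on a simply connected analytic open set, and let $\gamma$ be a dense disc in that set. Suppose that the differential of $\langle u,\omega\rangle$ vanishes at every point of $\gamma$. Then $\langle u,\xi\omega\rangle=0$ at every point of $\gamma$, for all $\xi\in[\g,\g]$.
\end{proposition}

The construction of the Lie algebra $\h$ in the following proof is that of \cite{BCFN}.

\begin{proof}
By continuity we may pass to a Zariski open set, and so assume that the bundle is trivial, with $\nabla=d-A$. Let $Y$ be a fundamental matrix, so that $dY=AY$, and use it to identify $\g$ with a subalgebra of $\mathfrak{gl}_r$. Then $u=u_0Y^{-1}$ for a constant row vector $u_0$.

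Let $\mathcal V\subset B\times\mathrm{GL}_r$ be the Zariski closure of the disc $\tilde\gamma=(\gamma,Y\circ\gamma)$. It is irreducible and dominates $B$. Write $y$ for the coordinate on $\mathrm{GL}_r$, and consider on $\mathcal V$ the form
\[
\Theta=y^{-1}dy-y^{-1}Ay,\qquad d\Theta=-\Theta\wedge\Theta.
\]
We work on the open set where $\mathcal V$ is smooth and $\Theta$ has maximal rank.

If $v$ is a local vector field in the kernel of $\Theta$, Cartan's formula gives $L_v\Theta=0$. So the image of $\Theta$, regarded as a point of a Grassmannian, is constant along the kernel. The disc $\tilde\gamma$ is tangent to the kernel and is Zariski dense. Hence the image is a fixed subspace $\h\subset\mathfrak{gl}_r$. The equation for $d\Theta$ shows that $\h$ is a Lie subalgebra. Let $L$ be the smallest algebraic group whose Lie algebra contains $\h$.

The function $p=y^{-1}Y$ on $\mathcal V$ satisfies $dp=-\Theta p$, and equals $1$ on $\tilde\gamma$. So it takes values in $L$ near a general point of $\tilde\gamma$. Choosing an algebraic multisection $\sigma$ of $\mathcal V\to B$ through a nearby point, we find that $Y(a)\in\sigma(a)L$ on an open set. The Zariski closure of the graph of $Y$ is generically a torsor under the Galois group. Therefore $\g\subset\operatorname{Lie}L$. A linear Lie algebra has the same derived algebra as its algebraic hull \cite[Corollary 7.9]{Bor}, so $[\g,\g]\subset\h$.

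Finally, on $\mathcal V$ we have
\[
d(u_0y^{-1}\omega)=u_0y^{-1}\nabla\omega-u_0\Theta y^{-1}\omega.
\]
By hypothesis, on $\tilde\gamma$ the function $u_0y^{-1}\omega$ is constant and the covector $u_0y^{-1}\nabla\omega\in T^*B$ is zero. Both statements then hold on $\mathcal V$. Thus $u_0\xi y^{-1}\omega=0$ on $\mathcal V$ for all $\xi\in\h$.
\end{proof}

\section{The connection generated by the volume form}\label{sec:irr}

\subsection{Twisted de Rham cohomology}

\begin{definition}
An \emph{admissible function} is a regular function $f$ on $X_K$ of one of the following two types.
\begin{enumerate}
\item[(T)] $X=\Gm^n$, and the Newton polytope of $f$ contains the origin in its interior. We put $\omega=d\log z_1\wedge\dots\wedge d\log z_n$.
\item[(A)] $X=\A^n$, and $f$ has degree $N\geq2$ and nonsingular leading form $H\in\C[x_1,\dots,x_n]$. We put $\omega=dx_1\wedge\dots\wedge dx_n$.
\end{enumerate}
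\end{definition}

If $f$ and $f'$ have the same type, and in type (A) the same degree, then $f(x)+f'(x')$ is again admissible.

For admissible $f$, put
\[
\cH=\Omega^n(X_K)[\tau^{\pm1}]\big/(d-\tau\,df\wedge)\,\Omega^{n-1}(X_K)[\tau^{\pm1}].
\]
It carries the operators $\nabla_\tau=\partial_\tau-f$ and $\nabla_\partial=\partial-\tau\,\partial f$, where a derivation $\partial$ of $K/\C$ acts on coefficients.

The Fourier transform of a holonomic module on the line with regular singularities, including at infinity, becomes free of finite rank over $K[\tau^{\pm1}]$ when $\tau$ is inverted \cite[Chapter V]{Sab1}. This applies to $\cH$, which arises in this way from the Gauss--Manin system of $f$.

Let $\cN\subset\cH$ be the $K[\tau^{\pm1}]$-submodule generated by $\omega$ and all its derivatives. After shrinking $B$, both $\cN$ and $\cH$ are connections on $B\times\Gm$. The module attached to $f(x)+f'(x')$ is the tensor product of those attached to $f$ and $f'$.

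\subsection{Irreducibility}

Let $c$ be a new variable, let $g=f-c$, and let $\alpha$ be a rational number which is not an integer. Consider the top cohomology of the complex
\begin{equation}\label{kummer}
\big(\Omega^\bullet(X_K)[c][g^{-1}]\,g^{-\alpha},\ d\big).
\end{equation}
Tensoring it with $K(c)$ gives a connection $E_\alpha$ at the generic point of $B\times\A^1$. This is an eigenspace in the Gauss--Manin connection of a cyclic cover of $\{g\neq0\}$, so it has regular singularities.

\begin{lemma}\label{hodge}
For infinitely many classes $\alpha$ modulo $\Z$, and a suitable representative of each, the class of $g^{-\alpha}\omega$ generates an irreducible or zero subconnection of $E_\alpha$.
\end{lemma}

\begin{proof}
A polarisable complex variation of Hodge structure on a smooth quasi-projective variety is a direct sum of subvariations whose local systems are irreducible \cite[Proposition 1.13]{Del2}. If one step of its Hodge filtration has rank one, that step lies in a single summand. So it is enough to find, over a dense open subset of $B\times\A^1$, such a variation and a horizontal map to $E_\alpha$ which takes a generator of a rank one step to $g^{-\alpha}\omega$.

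\emph{Type (T).} Take $\alpha=1/q$ with $q$ large. We use the relevant eigenspace of $H^n$ of an equivariant smooth projective model of the cover $y^q=g$. Its step $F^n$ consists of the square integrable forms $hg^{-\alpha}\omega$ with $h$ regular on $\{g\ne0\}$.

Integrability along the smooth divisor $g=0$ forces $h$ to be a Laurent polynomial. Fix a smooth projective toric compactification of $X$. If $g$ has a pole of order $e$ along a boundary divisor, integrability there means $\operatorname{ord}h+e/q>0$. For large $q$ this implies that $h$ has no poles, so $h$ is constant.

Conversely, take a normal crossings compactification on which $f$ is a morphism to $\mathbb P^1$. For general $c$, the divisor $g=0$ is transverse to the boundary. The form $\omega$ has at most simple poles, and these occur only along toric divisors. Along each of them $f$ has a pole, by the condition on the Newton polytope. So $g^{-\alpha}\omega$ is square integrable, and it spans $F^n$.

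\emph{Type (A).} For $q\geq1$, the polynomial
\[
\tilde g(x,w)=w^{qN}g(x/w^q)
\]
is quasi-homogeneous of degree $1$, where $x_i$ has weight $1/N$ and $w$ has weight $1/(qN)$. It has an isolated singularity whenever $c$ is not a critical value of $f$, because $H$ is nonsingular. Let $\alpha=n/N+1/(qN)$ be the sum of the weights, and take $q$ so large that $\alpha\notin\Z$.

We use Steenbrink's description of $H^n(\{\tilde g=1\})$ \cite{Ste}. The eigenspace of the monodromy containing $dx\wedge dw/d\tilde g$ is pure and polarisable. Its Hodge pieces are the parts of weighted degree $0,1,2,\dots$ of the Jacobian ring of $\tilde g$. In particular, the smallest nonzero step of its Hodge filtration has rank one, and is spanned by $dx\wedge dw/d\tilde g$.

The open subset $w\neq0$ of $\{\tilde g=1\}$ is the cyclic cover $w^{qN}g=1$. There this form is a nonzero constant multiple of $w^{qn+1}\omega=g^{-\alpha}\omega$.
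\end{proof}

Let $E$ be a regular connection on the complement $U$ of a nonempty finite subscheme of $\A^1_K$, integrable also in the directions of $B$. We write $\widehat E$ for its localised Fourier transform. This is the module obtained from $E(U)$ by setting $\tau=\partial_c$ and $\nabla_\tau=-c$, and inverting $\tau$.

\begin{proposition}\label{irreducible}
The connection $\cN$ on $B\times\Gm$ is irreducible or zero. Up to a twist by a power of $\tau$, it is a subconnection of some $\widehat E$.
\end{proposition}

\begin{proof}
The terms of \eqref{kummer} are $\bigoplus_{j\in\Z}\Omega^\bullet(X_K)g^{-\alpha-j}$. The map
\[
g^{-\alpha-j}\eta\longmapsto\frac{\Gamma(\alpha)}{\Gamma(\alpha+j)}\,\tau^j\eta
\]
is an isomorphism from \eqref{kummer} to $(\Omega^\bullet(X_K)[\tau^{\pm1}],\,d-\tau\,df\wedge)$. Under this isomorphism,
\[
\partial\mapsto\nabla_\partial,\qquad \partial_c\mapsto\tau,\qquad c\mapsto-\nabla_\tau-\frac{\alpha-1}{\tau}.
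\]
Thus $\cH$ becomes a module over the ring $\cD$ generated by $K$, its derivations, $c$ and $\partial_c$, and $K(c)\otimes_{K[c]}\cH=E_\alpha$.

Suppose that some nonzero $\cD$-subquotient of $\cH$ is $K[c]$-torsion. Then, over $\overline K$, the $\tau$-connection $\cH$ has a rank one composition factor with a generator on which $\nabla_\tau$ acts by $-c_0-(\alpha-1)/\tau$, for some $c_0\in\overline K$. As there are finitely many composition factors, this happens for only finitely many classes $\alpha$ modulo $\Z$. Choose $\alpha$ as in Lemma \ref{hodge} outside these classes.

Assume that $\omega\neq0$ in $\cH$. Then $E=K(c)\otimes\cD\omega$ is irreducible and $\cD\omega$ has no torsion subquotients, so $\cD\omega$ is a simple $\cD$-module. A nonzero subconnection of $\cN$ meets $\cD\omega$ nontrivially. It therefore contains $\omega$ and equals $\cN$.

Finally, $\cD\omega$ embeds in $E(U)$ for a suitable $U$. Inverting $\tau$ gives the second assertion.
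\end{proof}

\section{Varying the temperature}\label{sec:temp}

Let $\cN_\tau$ be the restriction of $\cN$ to $B\times\{\tau\}$, and let $G_\tau$ be its Galois group. For real $\tau>0$ we identify the fibres by parallel transport along the positive axis.

\begin{proposition}\label{constant}
After shrinking $B$, the group $G_\tau$ is independent of $\tau>0$.
\end{proposition}

\begin{proof}
By Proposition \ref{irreducible} it is enough to treat $\widehat E$. We may assume that $E$ is a regular connection of rank $\rho$ on the complement in $B\times\A^1$ of finitely many disjoint graphs $c=c_j(a)$, and that $\widehat E$ has a basis $e_1,\dots,e_r$ consisting of sections of $E$.

Choose an angle $\theta$ with $|\theta|<\pi/4$ for which the rays $c_j+e^{i\theta}\R_{\geq0}$ are disjoint. Consider the contours which come from infinity along one of these rays, circle its endpoint once, and return. Equip each with a basis of horizontal sections $s$ of the dual of $E$. These twisted cycles form a basis of the rapid decay homology of $E\otimes e^{-\tau c}$. The homology groups form a local system $\Gamma$ on $B$, which does not depend on $\tau>0$.

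The period pairing between rapid decay homology and de Rham cohomology is perfect \cite{BE}. Hence the integrals $\int\langle s,e_i\rangle e^{-\tau c}dc$ form a fundamental matrix $\Pi_\tau$ for the dual of $\widehat E$.

Call a rank one local subsystem of a tensor construction on $\Gamma$ \emph{$\tau$-algebraic} if its image under $\Pi_\tau$ is an algebraic subbundle. We must show that this property is independent of $\tau>0$. A holomorphic map from $B$ to projective space is algebraic if it is algebraic on every curve. So we may restrict to a curve and work near one of its punctures, with local parameter $t$. We call a function \emph{moderate} if it is bounded by a power of $|t|^{-1}$.

The $c_j$ are distinct meromorphic functions of $t$. Cover the punctured disc by finitely many sectors, on each of which we can choose $\theta$ bounded away from the arguments of all the $c_j-c_l$. Take the circles of radius $|t|^b$ with $b$ large. The contours then form a semialgebraic family, and their distance from the singularities is bounded below by a power of $|t|$.

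Horizontal sections of a regular connection have moderate growth \cite[II.4.1]{Del1}. So on these contours $\langle s,e_i\rangle$ is bounded by a power of $|t|^{-1}+|c|$. In this basis of cycles we obtain
\[
\Pi_\tau=R_\tau\cdot\operatorname{diag}(e^{-\tau c_j}),
\]
where $R_\tau$ is moderate and each $c_j$ occurs $\rho$ times.

The function $e^{\tau\rho\sum c_j}\det\Pi_\tau$ is nonzero, is moderate on every sector, and is multiplied by a constant on going round the puncture. It is therefore a complex power of $t$ times a meromorphic function. It follows that $R_\tau^{-1}$ is moderate too.

Let $v$ be a nonzero tensor on $\Gamma$. On each sector, $\log\|\Pi_\tau v\|$ is thus equal, up to $O(\log|t|^{-1})$, to the maximum of $-\tau\operatorname{Re}\sum n_jc_j$ over the weights $(n_j)$ which occur in $v$. In particular,
\begin{equation}\label{growth}
\log\|\Pi_\tau v\|=\tau\log\|\Pi_1v\|+O(\log|t|^{-1}).
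\end{equation}

Now suppose that $v$ spans a local subsystem. We claim that the line spanned by $\Pi_\tau v$ extends over the puncture if and only if
\[
\log\|\Pi_\tau v\|=\operatorname{Re}\phi+O(\log|t|^{-1})\quad\text{for some }\phi\in\C[t^{-1}].
\]
If the line extends, then $\Pi_\tau v$ is a meromorphic vector times a scalar with meromorphic logarithmic derivative, and the estimate follows. Conversely, the estimate implies that $t^{-\lambda}e^{-\phi}\Pi_\tau v$ is meromorphic for a suitable $\lambda\in\C$. By \eqref{growth}, this criterion does not depend on $\tau$.
\end{proof}

We write $G$ for the common group. Shrinking $B$ again, we assume that $G$ is connected.

Let $\cN\boxtimes\cN$ be the tensor product of the two pullbacks of $\cN$ to $B\times B\times\Gm$. Its Galois group at each $\tau>0$ is $G\times G$. Suppose that $G$ is a torus, and write a fibre of $\cN_\tau$ as a sum of weight spaces $\bigoplus N_\chi$. At a point of the diagonal, define an operator $S$ which exchanges the two factors on each $N_\chi\otimes N_\chi$, and is zero on $N_\chi\otimes N_{\chi'}$ for $\chi\ne\chi'$. It commutes with $G\times G$. So it extends to a horizontal endomorphism of $\cN_\tau\boxtimes\cN_\tau$, which is given by the same rule along the whole diagonal.

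\begin{corollary}\label{spread}
Each of the following objects, defined separately for each $\tau>0$, is the restriction of an algebraic object which is horizontal in all variables, including $\tau$.
\begin{enumerate}
\item The subbundle of $\cN_\tau$ fixed by the unipotent radical of $G$.
\item If $G$ is reductive, the Casimir operator of $[\g,\g]$, for the Killing form, acting on $\cN_\tau$ and on $\cN_\tau\otimes\cN_\tau$.
\item If $G$ is a torus, the operator $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition \ref{constant} shows that these objects are preserved by parallel transport in $\tau$. It remains to prove that they depend algebraically on $\tau$.

Choose a countable algebraically closed field $k_0$ of definition for $B$ and $\cN$, and a number $\tau_0>0$ transcendental over $k_0$. Each object is canonically attached to the algebraic connection $\cN_{\tau_0}$. Hence it is fixed by $\operatorname{Aut}(\C/k_0(\tau_0))$, and so is the value at $\tau_0$ of an object defined over $k_0(\tau)$. Applying $\operatorname{Aut}(\C/k_0)$, we see that the same object over $k_0(\tau)$ works for every such $\tau_0$. These numbers are dense in the positive axis. So the object is horizontal, and therefore extends over all $\tau\in\Gm$.
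\end{proof}

\section{Unlikely intersections for partition functions}\label{sec:unlikely}

Let $f$ be admissible, with coefficients regular on $B$. In type (A), assume also that $H$ is real and positive definite. Let $u$ be the functional $\eta\mapsto\int e^{-f}\eta$, where the integral is over the compact torus in type (T) and over $\R^n$ in type (A). By Stokes' theorem, $u$ is a horizontal section of the dual of $\cH$ at $\tau=1$. Put $Z=\langle u,\omega\rangle$.

\begin{theorem}\label{unlikely}
Let $Q$ be a regular function on $B$. Suppose that $Z\neq0$ and $d\log Z=dQ$ in $T^*B$ at every point of some dense disc. Then for every derivation $\partial$ of $K/\C$, there is a translation invariant vector field $v$ on $X_K$ such that $\partial f-v(f)\in K$.
\end{theorem}

The conclusion is a linear condition over $K$, so we are free to shrink $B$. Since $Z\neq0$, the section $\omega$ is nonzero along the disc, and $\cN$ is irreducible.

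\subsection{The Galois group is a torus}

The unipotent radical of $G$ fixes a nonzero vector. By Corollary \ref{spread}(1) and irreducibility, it acts trivially. Hence $G$ is reductive.

Let $\cN^{(2)}\subset\cN\otimes\cN$ be the subconnection generated by $\omega\otimes\omega$. It is irreducible, by Proposition \ref{irreducible} applied to $f(x)+f(x')$. Its fibres are stable under $\g$, and so under the Casimir operator. By Corollary \ref{spread}(2) and Schur's lemma, the Casimir operator acts by scalars $\kappa_1$ on $\cN$ and $\kappa_2$ on $\cN^{(2)}$. If $\xi_i$ is an orthonormal basis of $[\g,\g]$, this gives
\begin{equation}\label{casimir}
\sum_i\xi_i\omega\otimes\xi_i\omega=\kappa\,\omega\otimes\omega,\qquad\kappa=\tfrac12\kappa_2-\kappa_1.
\end{equation}

The differential of $e^{-Q}Z$ vanishes along the disc. Twisting $\cN_1$ by a rank one connection does not change $[\g,\g]$. So Proposition \ref{ax} gives $\langle u,\xi_i\omega\rangle=0$ at a point of the disc. Pairing \eqref{casimir} with $u\otimes u$ there, we obtain $\kappa Z^2=0$. Hence $\kappa=0$.

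At this point, choose an irreducible $[\g,\g]$-quotient $N_\lambda$ of the fibre, of highest weight $\lambda$, in which $\omega$ has nonzero image $\bar\omega$. The orbit of a highest weight vector spans $N_\lambda^*$, so $\ell(\bar\omega)\neq0$ for some $\ell$ in this orbit. Pairing with $\ell\otimes\ell$ shows that $\bar\omega\otimes\bar\omega$ has nonzero component in the summand of $N_\lambda\otimes N_\lambda$ of highest weight $2\lambda$. On that summand, $\sum\xi_i\otimes\xi_i$ acts by $(\lambda,\lambda)$.

Therefore $(\lambda,\lambda)=\kappa=0$, so $\lambda=0$ and $\kappa_1=0$. The Casimir operator thus vanishes on a faithful representation of $[\g,\g]$. We conclude that $[\g,\g]=0$, and $G$ is a torus.

\subsection{The volume form spans a horizontal line}

Let $\cN'\subset\cN\boxtimes\cN$ be the subconnection generated by $\omega\boxtimes\omega$. It is irreducible, by Proposition \ref{irreducible} applied to $f_a(x)+f_{a'}(x')$ over $B\times B$.

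The operator $S^2$ is the projection onto a sum of weight spaces of $G\times G$, so it preserves $\cN'$. At a point of the diagonal where $\omega\ne0$, it sends $\omega\otimes\omega$ to $\sum\omega_\chi\otimes\omega_\chi\neq0$. By Corollary \ref{spread}(3) and irreducibility, $S^2$ is the identity on $\cN'$. At this point, then, $\omega$ has a single weight, and $S$ fixes $\omega\otimes\omega$.

The morphism $1-S:\cN'\to\cN\boxtimes\cN$ therefore has a nonzero kernel, and so it is zero. In a local horizontal frame of $\cN_1$, this says that
\[
\omega(a)\otimes\omega(a')=\omega(a')\otimes\omega(a).
\]
So $\omega$ spans a horizontal line in $\cN_1$. Since $\nabla_\partial\omega=-(\partial f)\omega$, for each $\partial$ there are $\eta\in K$ and $\psi\in\Omega^{n-1}(X_K)$ with
\begin{equation}\label{exact}
(\partial f+\eta)\,\omega=(d-df\wedge)\psi.
\end{equation}

\subsection{Proof of Theorem \ref{unlikely}}

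It remains to show that $\psi$ in \eqref{exact} can be taken to be translation invariant. For then $\psi=-\iota_v\omega$ with $v$ invariant, $d\psi=0$, and \eqref{exact} reads $\partial f+\eta=v(f)$.

\emph{Type (A).} The left side of \eqref{exact} has degree at most $N-1$. Suppose that the coefficients of $\psi$ have degree $e\geq1$, with leading part $\psi_e$. Then $dH\wedge\psi_e=0$. The partial derivatives of $H$ form a regular sequence, so $\psi_e=dH\wedge\psi'$ with $\psi'$ homogeneous. Replacing $\psi$ by $\psi+(d-df\wedge)\psi'$ preserves \eqref{exact} and lowers the degree. By induction, $\psi$ can be taken with constant coefficients.

\emph{Type (T).} Let $\overline X$ be a smooth projective toric compactification of $X_K$. Choose a smooth projective compactification $Y\to\overline X$, with normal crossings boundary $D$, on which $f$ is a morphism to $\mathbb P^1$. Let $D_\infty$ be the polar divisor of $f$. Consider the complex
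\[
F=\big[\,\Omega_Y^{n-1}(\log D)\xrightarrow{\ d-df\wedge\ }\Omega_Y^n(\log D)(D_\infty)\,\big],
\]
placed in degrees $n-1$ and $n$. It is a step of the irregular Hodge filtration. By the theorem of Esnault, Sabbah and Yu \cite[Theorem 1.2.2]{ESY}, the map from $\mathbb H^n(Y,F)$ to the twisted de Rham cohomology of $X_K$ is injective.

Cover $Y$ by affine open sets $Y_i$ on which $\partial$ extends to a derivation $\partial_i$ tangent to $D$. We also write $\partial$ for the extension which kills the torus coordinates, and put $\psi_i=\iota_{\partial_i-\partial}\,\omega$ on $Y_i\cap X_K$. The differences $\psi_i-\psi_j$ are logarithmic forms. Moreover,
\[
(\partial f+\eta)\omega-(d-df\wedge)\psi_i=(\partial_if+\eta)\omega-L_{\partial_i}\omega
\]
is a section of $\Omega^n_Y(\log D)(D_\infty)$. These data form a \v Cech cocycle for $F$ whose de Rham class is that of $(\partial f+\eta)\omega$.

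That class is zero by \eqref{exact}, so by injectivity the cocycle is a coboundary. Hence there are logarithmic forms $\psi_i'$ on $Y_i$ such that the forms $\psi_i+\psi_i'$ glue to a solution $\psi$ of \eqref{exact}.

At the generic point of each boundary divisor of $\overline X$, both $\partial$ and $\partial_i$ are tangent to the boundary. So $\psi$ is logarithmic there. Its coefficients in the basis of invariant forms have no poles on $\overline X$, and are therefore constant. \qed

\section{Proofs of Theorems \ref{main} and \ref{components}}\label{sec:proof}

The set $\mathcal S$ is a real analytic subset of $\R^k$. So its connected components are locally finite, and any two points of one component are joined by a path which is analytic except at finitely many points \cite{BM}.

\subsection{Proof of Theorem \ref{components}}

Say that two potentials are \emph{equivalent} if they differ by a translation and an additive constant. Equivalence classes are closed. On the torus this follows from compactness. On $\R^d$ it holds because translation by $\sigma$ changes the part of degree $N-1$ by $\sigma\cdot\nabla H$, and this determines $\sigma$. It is therefore enough to show that, along an analytic arc $m(s)$ in $\mathcal S$, the class of $P_{m(s)}$ is locally constant outside a discrete set of $s$.

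Let $B$ be the smooth locus of the Zariski closure of the arc in $\C^k$, and let $f=P_m$ over $K=\C(B)$. If $M=\R^d$, then $f$ is admissible of type (A).

If $M=\T^d$, write $f$ as a Laurent polynomial in $z_j=e^{ix_j}$. Its support is symmetric about the origin, because $f$ is real along the arc. We may assume that $f$ is nonconstant. It is then admissible of type (T) on the quotient torus whose character group is generated by the support. Passing to this quotient changes $Z$ only by a constant factor.

The arc extends locally to a dense disc. On a small such disc $Z\ne0$, and \eqref{critical} holds by analytic continuation. Theorem \ref{unlikely} now gives, outside a discrete set of $s$,
\[
\frac{d}{ds}P_{m(s)}=v(s)\cdot\nabla P_{m(s)}+\eta(s),
\]
with $v(s)\in\C^d$ and $\eta(s)\in\C$ analytic in $s$. Taking real parts, we may assume that they are real. The solutions of this transport equation evolve by translations and additive constants. \qed

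\subsection{Theorem \ref{main}, case (1)}

The energy
\[
\beta\int V\,d\mu+\frac\beta2\iint W(x-y)\,d\mu(x)\,d\mu(y)
\]
is a polynomial $\mathcal E$ in finitely many moments of $\mu$. As $W$ is even, $P_m=\beta(V+W*\mu)$ up to a constant. So $m\mapsto\mu_m$ is a bijection from $\mathcal S$ to the set of solutions of \eqref{selfcons}.

On the torus the moments are bounded. Hence $\mathcal S$ is compact and has finitely many components. By Theorem \ref{components}, each consists of translates of one measure. If $\mu$ and its translate by $\sigma$ both satisfy \eqref{selfcons}, then $V(\cdot+\sigma)-V$ is constant. Integrating over $\T^d$ shows that the constant is zero. \qed

\subsection{Theorem \ref{main}, case (2)}

We use the same energy. Put $N=\max(\deg V,\deg W)$. The leading form of $P_m$ is that of $\beta(V+W)$, so Theorem \ref{components} applies. Since $V$ grows at least quadratically, $V(\cdot+\sigma)-V$ is constant only for $\sigma=0$. So every component of $\mathcal S$ is a point, and it suffices to show that $\mathcal S$ is bounded.

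For a solution $\mu$ of \eqref{selfcons}, integration by parts gives
\[
\int x\cdot\nabla V\,d\mu+\frac12\iint(x-y)\cdot\nabla W(x-y)\,d\mu(x)\,d\mu(y)=\frac d\beta.
\]
If $\deg W<\deg V$, the first integrand is at least $\varepsilon|x|^N-C$, and the second is $O(1+|x|^{N-1}+|y|^{N-1})$. So $\int|x|^Nd\mu$ is bounded independently of $\mu$.

Otherwise $N=\deg W$. The first integrand is then at least $\varepsilon|x|^2-C$, and the second is at least $\varepsilon|x-y|^N-C$. This bounds the mean of $\mu$ and, by Jensen's inequality, its centred moment of order $N$.

In both cases all moments of order at most $N$ are bounded. Hence $\mathcal S$ is compact and discrete, and so it is finite. \qed

\end{document}
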